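\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\XX}{\mathscr{X}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\KK}{\mathscr{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Db}{\mathrm{D}^b}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\kb}{\overline{k}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
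\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spl}{Spl}
\DeclareMathOperator{\Supp}{Supp}

\title[Semi-Homogeneous Sheaves on Irregular Varieties]{Semi-Homogeneous Sheaves and Twisted Derived Equivalences of Irregular Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Lane described twisted Fourier--Mukai partners of torsors under abelian varieties as moduli spaces of simple semi-homogeneous sheaves. We extend this description to all smooth projective varieties, over any field and with Brauer classes on both sides. Every twisted derived equivalence is the composite of an equivalence linear over the Albanese variety and the transform attached to a moduli stack of simple semi-homogeneous bundles. If the Albanese map contracts no curve of canonical degree zero, then every partner is itself a moduli space of simple semi-homogeneous sheaves. An example shows that stacks cannot be avoided in general.
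\end{abstract}
\maketitle

\section*{Introduction}

An equivalence $\Phi:\Db(Y,\beta)\to\Db(X,\alpha)$ between twisted smooth projective varieties exhibits $Y$ as a moduli space for the objects $\Phi(k(y))$. To classify the partners of $X$, one therefore wants to know what these objects can be. When $X$ is a torsor under an abelian variety and $\alpha=0$, Lane \cite[Theorems A and B]{La24}, building on \cite{Mu78,Or02,dJO22}, showed that moduli spaces of simple semi-homogeneous sheaves are twisted partners of $X$. He also showed that $Y$ must be such a space if the characteristic is $0$, if $\beta$ is geometrically trivial, or if $Y$ is a torsor under an abelian variety. R.~Li \cite{Li25} allowed $\alpha\neq0$ in characteristic $0$. Related results on abelian varieties appear in \cite{Kur24,LLT25,La26,Ola26}.

Here we remove the assumption that $X$ is a torsor. Let $L$ be an abelian variety of automorphisms of the gerbe of $\alpha$. By an \emph{$L$-sheaf} we mean a simple $L$-invariant twisted vector bundle on an orbit of $L$ in $X$. These are our \emph{simple semi-homogeneous sheaves}. We call $L$ \emph{admissible} if every orbit carries an $L$-sheaf and all $L$-sheaves have the same Hilbert polynomial. Proposition~\ref{p:rank} turns this into a condition on the orders of stabilizers. For admissible $L$, the $L$-sheaves form an open subspace of the space of simple sheaves, which we call a \emph{moduli space of simple semi-homogeneous sheaves}.

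\begin{thmx}[Theorem~\ref{t:moduli}]\label{A}
Let $(X,\alpha)$ be a twisted variety over a field, and let $M$ be a moduli space of simple semi-homogeneous sheaves on it, with universal obstruction $\mu$. Then $M$ is smooth and projective, and the universal sheaf induces an equivalence $\Db(M,\mu^{-1})\to\Db(X,\alpha)$.
\end{thmx}

Call an integral curve $\Delta\subset X_{\kb}$ \emph{null} if it is contracted by the Albanese map and $K_X\cdot\Delta=0$. In the absence of null curves, Theorem~\ref{A} produces every equivalence.

\begin{thmx}[Theorem~\ref{t:converse}]\label{B}
Let $\Phi:\Db(Y,\beta)\to\Db(X,\alpha)$ be an equivalence over any field. If $X$ has no null curves, then $Y$ is a moduli space of simple semi-homogeneous sheaves on $(X,\alpha)$, the class $\beta^{-1}$ is the universal obstruction, and the kernel of $\Phi$ is a shift of a universal sheaf.
\end{thmx}

This applies to every variety which is finite over an abelian variety, and more generally whenever $K_X$ or $-K_X$ is ample on the Albanese fibers. For torsors it gives the theorems of Lane and Li with no condition on the characteristic, on $Y$, or on the Brauer classes. When the Albanese variety is trivial it gives the reconstruction theorem of Bondal and Orlov \cite{BO01}.

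The conclusion of Theorem~\ref{B} fails for K3 surfaces, so a statement about all varieties has to allow for equivalences which take place inside the Albanese fibers. Our main result says that, apart from semi-homogeneous transforms, nothing else occurs.

\begin{thmx}[Theorem~\ref{t:general}]\label{C}
Let $\Phi:\Db(Y,\beta)\to\Db(X,\alpha)$ be an equivalence between arbitrary twisted varieties over any field. There are a smooth proper moduli stack $\MM$ of simple semi-homogeneous bundles on $(X,\alpha)$, with finite stabilizers, and a morphism $\MM\to\Alb_Y$, such that $\Phi$ is a composite of equivalences
\[
\Db(Y,\beta)\longrightarrow\Db(\MM,\mu^{-1})\longrightarrow\Db(X,\alpha).
\]
The first is linear over $\Alb_Y$, and the second is given by the universal bundle.
\end{thmx}

One would like $\MM$ to be a variety. Example~\ref{e:stack} shows that this is impossible in general, already for untwisted complex threefolds. A variety does suffice under the following hypothesis, which holds for all varieties of maximal Albanese dimension.

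\begin{thmx}[Theorem~\ref{t:birational}]\label{D}
In Theorem~\ref{C}, suppose that $k=\kb$, that some closed point of $X$ lies on no null curve, and that either $\operatorname{char}k=0$ or $\beta=0$. Then $Y$ is $K$-equivalent to a moduli space of simple semi-homogeneous sheaves on $(X,\alpha)$.
\end{thmx}

We have not been able to prove Theorem~\ref{D} when $\beta\ne0$ in positive characteristic. Our last result is a finiteness statement. It gives cases of Kawamata's finiteness conjecture \cite{Kaw02}, in twisted form and in every characteristic.

\begin{thmx}[Theorem~\ref{t:finite}]\label{E}
Let $(X,\alpha)$ be any twisted variety over an algebraically closed field. Up to autoequivalences of $\Db(X,\alpha)$, finitely many stacks $\MM$ suffice in Theorem~\ref{C}. If $X$ has no null curves, then $(X,\alpha)$ has finitely many partners $(Y,\beta)$ up to isomorphism.
\end{thmx}

The main input is Rouquier's isomorphism \cite{Rou11}, in the twisted form due to Olsson \cite{Ols25}. Its use to study the Albanese map and the support of a kernel goes back to \cite{PS11,LO20,CLP22,CL22}. The last three papers work with those line bundles on $Y$ which $\Phi$ carries to line bundles on $X$; the stack $\MM$ accounts for the others. Our $L$-sheaves are modeled on Polishchuk's Lagrangian-invariant sheaves \cite{Pol12}. Theorem~\ref{A} is proved by the intersection theorem method of \cite{BKR01,BM02}. We do not use the classification of point objects in \cite{dJO22}.

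\subsection*{Outline}
Section~\ref{s:1} describes the $L$-sheaves. Theorems~\ref{A} and~\ref{B} are proved in Section~\ref{s:2}, Theorems~\ref{C} and~\ref{D} in Section~\ref{s:3}, and Theorem~\ref{E} in Section~\ref{s:4}.

\subsection*{Notation and Conventions}
A \emph{twisted variety} $(X,\alpha)$ is a smooth, projective, geometrically connected $k$-scheme $X$ with a $\Gm$-gerbe $\XX\to X$ of class $\alpha\in\Br(X)$. Sheaves on $(X,\alpha)$ are coherent and $\alpha$-twisted. On a smooth stack, $\Db$ denotes twisted perfect complexes. Equivalences are $k$-linear and exact, and so have unique kernels \cite{CS07}. Whether a kernel gives an equivalence can be checked over $\kb$ \cite[Appendix A]{La24}. We write $a_X:X\to\Alb_X$ for the map to the Albanese torsor, $P_X=\Pic^0_{X,\red}$, and $q(X)=\dim P_X$. Over $\kb$, points are closed points.

Let $\Spl$ be the algebraic space of simple sheaves on $(X,\alpha)$. The stack of simple sheaves is a $\Gm$-gerbe over it, whose class is the \emph{universal obstruction}. Fix an ample $\OO_X(1)$ and a nonzero twisted vector bundle $V$. The Hilbert polynomial of $F$ is $m\mapsto\chi(V(-m),F)$, and stability means the corresponding Gieseker stability. Twisted sheaves are modules over an Azumaya algebra, so by the construction of Simpson and Langer \cite[Theorem 1.1]{Lan14} the stable sheaves with a given Hilbert polynomial form a quasi-projective open subspace of $\Spl$.

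We use the following facts over an algebraically closed field.
\begin{enumerate}
\item[(F1)] The automorphisms of the gerbe $\XX$ form a group $\Aut(X,\alpha)$, locally of finite type, with an exact sequence $1\to\Pic_X\to\Aut(X,\alpha)\to\Aut_X$. Conjugation by an equivalence $\Phi:\Db(Y,\beta)\to\Db(X,\alpha)$ is an isomorphism $\rho_\Phi:\Aut^0(Y,\beta)\to\Aut^0(X,\alpha)$ of algebraic groups \cite[Theorems 1.1 and 1.9]{Ols25}.
\item[(F2)] A complex on $(X,\alpha)$ with finite support, $\End=k$ and $\Ext^{<0}=0$ is a shifted skyscraper sheaf \cite[Lemma 4.5]{Huy06}.
\item[(F3)] For an equivalence $\Phi$, the points $y$ such that $\Phi(k(y))$ is a sheaf form an open set $U$, over which the kernel is a flat family of simple sheaves. The resulting map $U\to\Spl$ is an open immersion, since $U$ is smooth and the map is injective on points and bijective on tangent spaces. It pulls the universal obstruction back to $\beta^{-1}$. See \cite[Lemma 3.31]{Huy06} and the proof of \cite[Proposition 2.6]{La24}.
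\end{enumerate}
Recall also that an abelian subvariety of a connected algebraic group is central.

\section{Semi-Homogeneous Sheaves on Orbits}\label{s:1}

In this section $k=\kb$. We fix a twisted variety $(X,\alpha)$ and an abelian subvariety $L\subset\Aut(X,\alpha)$. Let $C$ be its image in $\Aut_X$, and let $c=\dim C$.

By the rigidity lemma, an abelian subvariety of $C$ which fixes a point acts trivially. So the stabilizers of $C$ are finite, and each orbit $O$, with its reduced structure, is a torsor under an abelian variety of dimension $c$. The restriction $P_X\to\Pic^0_O$ is surjective, since the classes $g^*\OO_X(1)\otimes\OO_X(-1)$, $g\in C$, already restrict onto $\Pic^0_O$. Dually, $a_X$ is finite on $O$.

\begin{defn}
An object is \emph{$L$-invariant} if $L(k)$ fixes its isomorphism class, and $L$ is \emph{isotropic} if there is a nonzero $L$-invariant object. An \emph{$L$-sheaf} is a simple $L$-invariant twisted vector bundle on an orbit, viewed as a sheaf on $X$. We say that $L$ is \emph{admissible} if every orbit carries an $L$-sheaf and all $L$-sheaves have the same Hilbert polynomial.
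\end{defn}

The following extends Mukai's structure theory \cite{Mu78}; compare \cite{Pol12,Li25}.

\begin{prop}\label{p:orbit}
Let $O$ be an orbit.
\begin{enumerate}
\item Every $L$-invariant sheaf with set-theoretic support $O$ has a finite filtration whose quotients are $L$-sheaves.
\item If $F$ is an $L$-sheaf on $O$, then $F$ is stable, and the $L$-sheaves on $O$ are the sheaves $F\otimes\xi$ with $\xi\in P_X$. They form a family of dimension $c$.
\item For such $F$, only finitely many $L$-sheaves $F'$ satisfy $\Ext^*_X(F,F')\ne0$.
\end{enumerate}
\end{prop}

\begin{proof}
A translation invariant coherent $\OO_O$-module $H\neq0$ is locally free, and is a direct sum of unipotent bundles tensored with elements of $\Pic^0_O$ \cite[Theorem 4.17]{Mu78}. Consequently:
\begin{itemize}
\item[($*$)] the set of $\xi\in\Pic^0_O$ with $H^*(O,H\otimes\xi)\ne0$ is finite and nonempty, and $H^0(O,H\otimes\xi)\neq0$ for each such $\xi$.
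\end{itemize}

Filter an $L$-invariant sheaf by the powers of the ideal of $O$, and refine by the Harder--Narasimhan filtration. The graded pieces are $L$-invariant, because $L$ is connected and so preserves Hilbert polynomials. The group $L(k)$ permutes the finitely many stable factors of each piece. Being divisible, it fixes them. An $L$-invariant twisted $\OO_O$-module is locally free, so we obtain a filtration by stable $L$-sheaves. This proves (1).

Let $F,F'$ be stable $L$-sheaves on $O$. Applying $(*)$ to $\mathcal Hom(F,F')$ and to its dual gives nonzero maps $F\otimes\xi\to F'$ and $F'\otimes\xi'\to F$. So the reduced Hilbert polynomials agree, and $F\otimes\xi\simeq F'$. If $F\not\simeq F'$, then $\Hom(F,F')=0$, and hence $\Ext^1_O(F,F')=0$ by $(*)$. It follows that an $L$-invariant bundle $G$ on $O$ is a direct sum of bundles, each filtered by copies of a single stable $L$-sheaf $F$. If $G$ is simple, there is one summand, and the nonzero endomorphism $G\twoheadrightarrow F\hookrightarrow G$ shows that $G=F$. Finally, $F\otimes\xi\simeq F$ implies that $\xi|_O$ is killed by the rank of $F$. This proves (2).

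For (3), $F'$ must be supported on $O$, so $F'=F\otimes\xi$. Apply $(*)$ to the $\OO_O$-modules $\mathcal Ext^j_X(F,F)$ and use the local-to-global spectral sequence.
\end{proof}

To compare different orbits we need three lemmas. The first is the determinant argument of \cite{Kaw02}.

\begin{lem}\label{l:det}
Let $E\in\Db(X,\alpha)$.
\begin{enumerate}
\item If $N$ is a line bundle with $E\otimes N\simeq E$, then $N$ is torsion on the normalization of each component of $\Supp E$, of order bounded in terms of $E$.
\item If $f:X\to A$ is a morphism to an abelian variety and $E\otimes f^*\xi\simeq E$ for all $\xi\in\hat A$, then $f(\Supp E)$ is finite.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Z$ be the normalization of a component. Some cohomology sheaf of $E$ pulls back to a sheaf of rank $r>0$ on $Z$, which modulo torsion is locally free in codimension one. Taking determinants shows that $N^r$ is trivial outside codimension two, hence on $Z$. In (2) we conclude that $\hat A\to\Pic_Z$ is zero on points, since $\hat A(k)$ is divisible. So $Z\to A$ is constant.
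\end{proof}

\begin{lem}\label{l:dimension}
Let $E\ne0$ be $L$-invariant. Then $\dim L\le q(X)$, and if equality holds, then $\dim a_X(\Supp E)=c$. Moreover, $Q=(L\cap\Pic_X)^0_{\red}$ restricts trivially to every orbit.
\end{lem}

\begin{proof}
The support of $E$ is a union of orbits, and by Lemma~\ref{l:det} it has finite image in the quotient $\hat Q$ of $\Alb_X$. Therefore
\[
c\le\dim a_X(\Supp E)\le q(X)-\dim Q=q(X)-\dim L+c .
\]
The map $X\to\hat Q$ contracts one orbit, and hence all of them.
\end{proof}

In particular, if $X$ is an abelian variety and $\alpha=0$, then the stabilizer of an $L$-sheaf has dimension exactly $\dim X$, since it contains $L$ and the kernel of $\hat X\to\hat C$. So $L$-sheaves are semi-homogeneous in the sense of \cite{La24}.

\begin{lem}\label{l:action}
If $L$ is isotropic, then $L\to\Aut(X,\alpha)$ lifts to an action of $L$ on the stack $\XX$.
\end{lem}

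\begin{proof}
Restricting a cohomology sheaf of an invariant object to an orbit and using Proposition~\ref{p:orbit}, we find an $L$-sheaf $F$. Since $L$ is reduced, it fixes the point $F\in\Spl$ scheme-theoretically. Consider the group stack of pairs $(g,\phi)$, where $g$ is an automorphism of $\XX$ lying over $L$ and $\phi:g^*F\simeq F$. Since $F$ is simple and of weight one, the projection from this stack to $L$ is an isomorphism. It acts on $\XX$ through $g$.
\end{proof}

Suppose now that $L$ is isotropic. By the last assertion of Lemma~\ref{l:dimension}, the $L$-sheaves do not change if we replace $L$ by a complement of $Q$ up to isogeny. \emph{For the rest of this section we assume that $L\to C$ is an isogeny.} The stabilizer $L_x$ of $x\in X$ is then a finite group scheme. The automorphism group of $x$ in $[\XX/L]$ is a central extension
\[
1\to\Gm\to\mathcal G_x\to L_x\to1 .
\]
Let $Z_x\subset L_x$ be the radical of its commutator pairing.

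The orbit map $o_x:L\to\XX$ trivializes the pullback of $\alpha$ to $L$. Pushing forward $\OO_L$ as a twisted sheaf, we get an $L$-invariant bundle $G_x$ of rank $|L_x|$ on the orbit of $x$. These bundles form a flat twisted family over $X$, obtained by pushing forward along the finite morphism $L\times X\to X\times X$, $(\ell,x)\mapsto(\ell x,x)$. In particular, $\chi(K,G_x)$ is independent of $x$ for every $K\in\Db(X,\alpha)$.

\begin{prop}\label{p:rank}
The orbit of every point $x$ carries an $L$-sheaf $F$, and
\[
\chi(K,F)=\chi(K,G_x)\big/\sqrt{|L_x|\,|Z_x|}\qquad\text{for all }K\in\Db(X,\alpha).
\]
Thus $L$ is admissible if and only if $|L_x|\,|Z_x|$ is independent of $x$. This holds if $C$ acts freely.
\end{prop}

\begin{proof}
Weight one representations of $\mathcal G_x$ correspond to $L$-equivariant twisted bundles on the orbit. Let $F$ correspond to an irreducible one. The abelian variety $L$ acts trivially on the vector space $\End(F)$, so all endomorphisms of $F$ are equivariant and $F$ is simple.

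The center of $\mathcal G_x$ acts on the representation by a character, whose kernel maps isomorphically to $Z_x$. The quotient of $\mathcal G_x$ by this kernel is a nondegenerate theta group over $L_x/Z_x$. Its unique irreducible representation of weight one has dimension $\sqrt{|L_x/Z_x|}$ \cite[Chapitre V]{MB85}. Comparing ranks, we see that $G_x$ is filtered by $\sqrt{|L_x||Z_x|}$ sheaves $F\otimes\xi$. This gives the formula.

If $C$ acts freely, then $L_x=\ker(L\to C)$ for all $x$. The commutator pairings define a morphism from $X$ to the affine scheme of bilinear pairings on this group, so they are constant.
\end{proof}

\begin{rem}\label{r:quot}
Let $h$ be the Hilbert polynomial of some $L$-sheaf. The quotients of the sheaves $G_x\otimes\xi$ with Hilbert polynomial $h$ are parameterized by a relative Quot space $\Quot_h$, which is proper over $X\times P_X$. By Proposition~\ref{p:orbit}, every $L$-sheaf with polynomial $h$ occurs among them. Conversely, $G_x\otimes\xi$ is semistable and its Hilbert polynomial is proportional to $h$. So each of these quotients is semistable, and its stable factors are $L$-sheaves on the orbit of $x$.
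\end{rem}

\section{Moduli Spaces and Twisted Partners}\label{s:2}

\begin{defn}
Let $(X,\alpha)$ be a twisted variety over a field $k$. A \emph{moduli space of simple semi-homogeneous sheaves} is an open subspace of $\Spl$ whose $\kb$-points are exactly the $L$-sheaves, for some admissible $L$ over $\kb$.
\end{defn}

\begin{thm}\label{t:moduli}
If $k=\kb$ and $L$ is admissible, then the $L$-sheaves are the points of an open subspace $M_L\subset\Spl$. Over any field, a moduli space $M$ of simple semi-homogeneous sheaves is smooth, projective and geometrically connected, and the universal sheaf $\EE$ induces an equivalence $\Phi_\EE:\Db(M,\mu^{-1})\to\Db(X,\alpha)$.
\end{thm}

We use two results from commutative algebra. Let $R$ be a noetherian local ring of dimension $n$ containing a field, and let $0\to K_s\to\dots\to K_0\to0$ be a nonexact complex of finite free modules with homology of finite length. The new intersection theorem says that $s\ge n$. If $s=n$ and $H_0$ is the residue field, then $R$ is regular and $H_i=0$ for $i>0$ \cite{BI06}.

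\begin{proof}
We may assume that $k=\kb$. Let $n=\dim X$, and let $h$ be the Hilbert polynomial of the $L$-sheaves. By Remark~\ref{r:quot}, the $L$-sheaves form the image of the proper space $\Quot_h$ in the quasi-projective scheme of stable sheaves. Let $M$ be this image with its reduced structure. It is projective.

The supports of the sheaves in some irreducible component of $M$ cover $X$. This component is preserved by $P_X$, so it equals $M$ by Proposition~\ref{p:orbit}(2). The support of $\EE$ in $M\times X$ has fibers of dimension $c$ over both factors. Hence $M$ is integral of dimension $n$.

Fix $m\in M$, let $F=\EE_m$, and consider the twisted perfect complex
\[
K=Rp_{M*}R\mathcal Hom(p_X^*F,\EE).
\]
It has finite support by Proposition~\ref{p:orbit}(3). Let $R$ be the completed local ring of $M$ at a point $m'$ of this support. Over $R$, we can represent $K$ by a minimal free complex $K^0\to\dots\to K^n$, where $K^i$ has rank $\dim\Ext^i(F,\EE_{m'})$. The intersection theorem gives $K^0\ne0$ and $K^n\ne0$. By stability, the first condition forces $m'=m$. By Serre duality, the second gives a nonzero map $F\to F\otimes\omega_X$. Both sides are $L$-sheaves, so
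\begin{equation}\label{eq:omega}
F\otimes\omega_X\simeq F.
\end{equation}

Now $K^0=R$. Let $I$ be the ideal generated by the entries of $K^0\to K^1$, so that $H_0(K^\vee)=R/I$ has finite length. Over $R/I$ the identity of $F$ lifts to a map $F\otimes R/I\to\EE_{R/I}$, which is an isomorphism by flatness. As $M\to\Spl$ is a monomorphism, $R/I=k$. By \cite{BI06}, $R$ is regular and $K^\vee\simeq k(m)$. In particular $\dim\Ext^1(F,F)=n$. Thus $M$ is smooth and has the same tangent spaces as $\Spl$, so it is open in $\Spl$.

The left adjoint of $\Phi_\EE$ sends $F=\Phi_\EE(k(m))$ to $K^\vee\simeq k(m)$. The counit at $k(m)$ is nonzero, so it is an isomorphism. Hence $\Phi_\EE$ is fully faithful on the spanning class of skyscraper sheaves, and by \eqref{eq:omega} it commutes with the Serre functors on this class. Since $X$ is connected, $\Db(X,\alpha)$ is indecomposable, and $\Phi_\EE$ is an equivalence by \cite[Corollary 1.56]{Huy06}.
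\end{proof}

We turn to the converse. Given an equivalence $\Phi:\Db(Y,\beta)\to\Db(X,\alpha)$, we put, over $\kb$,
\[
E_y=\Phi(k(y)),\qquad L_\Phi=\rho_\Phi(P_Y)\subset\Aut(X,\alpha).
\]
Each $E_y$ is $L_\Phi$-invariant. Lemma~\ref{l:dimension} gives $q(Y)\le q(X)$, and by symmetry equality holds. So, with $C$ and $c$ attached to $L_\Phi$ as in Section~\ref{s:1},
\begin{equation}\label{eq:dim}
\dim L_\Phi=q(X),\qquad\dim a_X(\Supp E_y)=c .
\end{equation}
Since $\Phi$ commutes with Serre functors, $\dim X=\dim Y$ and $E_y\otimes\omega_X\simeq E_y$. By Lemma~\ref{l:det}, \emph{every curve in $\Supp E_y$ which is contracted by $a_X$ is null.}

\begin{thm}\label{t:converse}
For an equivalence $\Phi:\Db(Y,\beta)\to\Db(X,\alpha)$ over any field, the following are equivalent.
\begin{enumerate}
\item The map $a_X$ is finite on $\Supp E_y$ for every $y\in Y(\kb)$.
\item Up to shift, the kernel of $\Phi$ is a family of sheaves which identifies $Y$ with a moduli space of simple semi-homogeneous sheaves and $\beta^{-1}$ with the universal obstruction.
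\end{enumerate}
In this case $L_\Phi$ is admissible and $Y_{\kb}\simeq M_{L_\Phi}$. Both conditions hold if $X$ has no null curves.
\end{thm}

The proof rests on a pointwise statement.

\begin{prop}\label{p:point}
Let $k=\kb$ and $x\in X$. Suppose that none of the sets $\Supp E_y$ contains a curve through $x$ which is contracted by $a_X$. Then every $E_y$ whose support contains $x$ is a shift of an $L_\Phi$-sheaf.
\end{prop}

\begin{proof}
Write $L=L_\Phi$, and let $O$ be the orbit of $x$. We first show that any $\Supp E_y$ which meets $O$ equals $O$. A component $Z$ which meets $O$ is $C$-stable, so it contains $O$. The point $x$ is isolated in its fiber of $a_X|_Z$, so $\dim Z\le c$ by \eqref{eq:dim}, and $Z=O$. The claim follows because the support of a simple object is connected.

Fix such a point $y$. By Proposition~\ref{p:orbit}, the top cohomology sheaf of $E_y$ surjects onto an $L$-sheaf $F$. Thus $y$ lies in the support of $G=\Phi^{-1}(F)$. As $G$ is $P_Y$-invariant, $a_Y(\Supp G)$ is finite by Lemma~\ref{l:det}.

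Suppose that $\Supp G$ contains an integral curve $\Delta$. Let $V_Y\neq0$ be a twisted vector bundle on $Y$, and let $N=V_Y|_\Delta$. Since $a_Y$ contracts $\Delta$, the sheaf $N$ is $P_Y$-invariant, so $\Phi(N)$ is $L$-invariant. For $y'\in\Delta$ we have $\Ext^*(E_{y'},F)\ne0$, and so $\Supp E_{y'}=O$. Hence $\Phi(N)$ is supported on $O$. By Proposition~\ref{p:orbit}, the cohomology sheaves of both $\Phi(N)$ and $\Phi(k(y))$ are filtered by sheaves $F\otimes\xi$ with $\xi\in P_X$. The Hilbert polynomials of $N$ and $k(y)$ are therefore both scalar multiples of
\[
m\longmapsto\chi\big(\Phi(V_Y(-m)),F\big).
\]
This is absurd, since they are nonzero polynomials of degrees $1$ and $0$.

So $G$ has finite support. By (F2) it is a shift of $k(y)$, and $E_y$ is a shift of $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:converse}]
Condition (2) implies (1) because $a_X$ is finite on orbits. We saw above that (1) holds if there are no null curves.

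Assume (1), and work first over $\kb$. By Proposition~\ref{p:point}, every $E_y$ is a shifted $L_\Phi$-sheaf. By (F3) the shift is locally constant, so we may assume that it is zero, and the kernel is then a flat family. Its members have the same Hilbert polynomial, and their supports cover $X$ because $\Phi$ is essentially surjective. By Proposition~\ref{p:orbit}(2), $L_\Phi$ is admissible. The open immersion $Y_{\kb}\to M_{L_\Phi}$ of (F3) is an isomorphism, as the source is proper and the target is connected. The kernel defines $Y\to\Spl$ and the corresponding morphism of gerbes over $k$, so (2) follows.
\end{proof}

\begin{rem}
If $X$ is a torsor under an abelian variety, then over $\kb$ the group $\Aut^0(X,\alpha)$ is an abelian variety acting transitively on $X$ \cite{Ola26}. It acts transitively on $M_L$ by Proposition~\ref{p:orbit}(2). So every twisted partner of $(X,\alpha)$ is again a torsor under an abelian variety.
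\end{rem}

\section{Moduli Stacks and the Albanese Map}\label{s:3}

When $L$ is isotropic but not admissible, we replace orbits by torsors mapping to $X$. The construction uses the following standard descent statement.

\begin{lem}\label{l:descent}
Let $S$ be a smooth algebraic stack over $k$, and let $V_1,V_2\to S$ be smooth, proper and representable, each equipped with a $\Gm$-gerbe. A twisted perfect kernel on $V_1\times_SV_2$ which induces equivalences on all geometric fibers over $S$ induces an equivalence of the categories of twisted perfect complexes.
\end{lem}

\begin{proof}
Over each smooth chart of $S$, relative duality gives a right adjoint. The functor, the adjoint, the unit and the counit commute with base change, so they descend to $S$. On any perfect complex, the cones of the unit and counit are perfect and vanish on all geometric fibers. Hence they are zero.
\end{proof}

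Let $k=\kb$ and let $L$ be isotropic. Let $p:C\times X\to X$ be the projection, and embed $L$ diagonally in $\Aut(C\times X,p^*\alpha)$, acting on $C$ by translation. It is still isotropic, and its image $C$ now acts freely. By Proposition~\ref{p:rank} and Theorem~\ref{t:moduli}, the $L$-sheaves $F_t$ on $C\times X$ have a smooth projective moduli space $T$, and the universal sheaf $\EE_T$ gives an equivalence $\Phi_T$.

There is a second action of $C$ on $C\times\XX$, by translation on the first factor alone, with quotient $\XX$. It commutes with $L$. So it induces an action on $T$ and on its universal gerbe, for which $\EE_T$ is equivariant.

\begin{defn}
The \emph{moduli stack of simple semi-homogeneous bundles} attached to $L$ is $\MM=[T/C]$. We write $\mu$ for the class of the induced gerbe on it.
\end{defn}

A point of $\MM$ is a $C$-torsor, an equivariant map from it to $X$, and a simple $L$-invariant twisted bundle on the torsor. The stack $\MM$ is smooth and proper of dimension $\dim X$. The sheaf $F_t$ is supported on a fiber of
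\[
s:C\times X\to X,\qquad(g,x)\mapsto g^{-1}x,
\]
and the stabilizer of $t$ fixes the corresponding point of $X$. So the stabilizers of $\MM$ are finite. Lemma~\ref{l:descent}, with $S=BC$, shows that $\EE_T$ descends to an equivalence
\[
\Phi_\MM:\Db(\MM,\mu^{-1})\to\Db(X,\alpha).
\]
Its kernel on $\MM\times X$ pulls back to the flat family of sheaves $p_*F_t$ over $T$.

Over an arbitrary field, suppose that $L$ is defined over $\kb$ and is stable under $\Aut(\kb/k)$. Then $C$ descends to $k$. Indeed, it is the closure of its torsion of order invertible in $k$, which lies in \'etale subgroups of the center of $\Aut^0_X$. The Galois stable open subspace $T$ descends too. So $\MM$, $\mu$ and $\Phi_\MM$ are defined over $k$. This applies to $L_\Phi$ for any equivalence $\Phi$ defined over $k$.

\begin{thm}\label{t:general}
Let $\Phi:\Db(Y,\beta)\to\Db(X,\alpha)$ be an equivalence over any field, and let $\MM$ be the stack attached to $L_\Phi$. There is a morphism $a:\MM\to\Alb_Y$ such that the kernel $\KK$ of $\Phi^{-1}\circ\Phi_\MM$ is pushed forward from the derived fiber product $\MM\times_{\Alb_Y}Y$. In particular, this equivalence and its inverse are linear over $\Alb_Y$.
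\end{thm}

\begin{proof}
We first note that
\begin{equation}\label{eq:simple}
\End(\KK)=k,\qquad\Ext^{<0}(\KK,\KK)=0.
\end{equation}
Indeed, $\mathrm{id}\boxtimes\Phi$ carries $\KK$ to the kernel of $\Phi_\MM$. That kernel is the image of the structure sheaf of the diagonal of $X$ under the transpose of $\Phi_\MM$, applied to one factor of $X\times X$. Both functors are equivalences by Lemma~\ref{l:descent}.

Suppose that $k=\kb$. The abelian variety $\rho_{\Phi_T}^{-1}(L_\Phi)$ fixes all skyscraper sheaves on $T$, so it lies in $P_T$. We obtain a homomorphism $P_Y\simeq L_\Phi\to P_T$. It is pullback along a morphism $a:T\to\Alb_Y$, unique up to translation. Put $\delta(t,y)=a(t)-a_Y(y)$.

The pullback $\KK_T$ of $\KK$ to $T\times Y$ is the kernel of $\Phi^{-1}\circ Rp_*\circ\Phi_T$. Since $p$ is $L_\Phi$-equivariant, the definition of $a$ gives
\[
\KK_T\otimes\delta^*\xi\simeq\KK_T\qquad\text{for all }\xi\in\Pic^0(\Alb_Y).
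\]
By Lemma~\ref{l:det}, $\delta$ takes finitely many values on $\Supp\KK_T$. This support is connected, by \eqref{eq:simple} and the connectedness of $C$. So $\delta$ is constant on it. The support is also $C$-stable, and it surjects onto $T$ because $p_*F_t\neq0$. Hence $a$ is $C$-invariant and descends to $\MM$.

Now let $k$ be arbitrary. The homomorphism $P_Y\to P_T$ is Galois invariant, so it is defined over $k$. Pushing out $\Alb_T$ along its dual gives a morphism $a:\MM\to\mathbf A$, where $\mathbf A$ is a torsor under $\widehat{P_Y}$. The map $\delta=a-a_Y$ sends $\MM\times Y$ to the difference of the torsors $\mathbf A$ and $\Alb_Y$. We have shown that $\KK$ is supported over a single closed point $z$ of this difference.

Let $\Spec R$ be an affine neighborhood of $z$. Then $\KK$ lies in the $R$-linear dg category of twisted quasi-coherent complexes on $\delta^{-1}(\Spec R)$, and $R\End(\KK)$ is a dg $R$-algebra. By \eqref{eq:simple}, its truncation $\tau_{\le0}R\End(\KK)$ is an $R$-algebra isomorphic to $k$. So $z$ is a rational point, and it identifies $\mathbf A$ with $\Alb_Y$. Moreover, $\KK$ is a module over the $R$-algebra $k$ in this category. Such modules are exactly the complexes on the derived fiber of $\delta$ over $z$, the forgetful functor being pushforward (compare \cite{LO22}). That fiber is the derived fiber product in the statement.
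\end{proof}

Recall that two varieties are \emph{$K$-equivalent} if their canonical divisors become $\mathbb Q$-linearly equivalent on a common normal proper birational model.

\begin{thm}\label{t:birational}
Let $k=\kb$, and let $\Phi:\Db(Y,\beta)\to\Db(X,\alpha)$ be an equivalence. Suppose that some point of $X$ lies on no null curve, and that $\operatorname{char}k=0$ or $\beta=0$. Then $L=L_\Phi$ is admissible. Up to shift, $y\mapsto E_y$ defines a $K$-equivalence $Y\dashrightarrow M_L$, under which $\beta$ corresponds to $\mu^{-1}$.
\end{thm}

\begin{proof}
By Proposition~\ref{p:point} we may assume, after a shift, that some $E_y$ is an $L$-sheaf. Let $h$ be its Hilbert polynomial. For $y$ in a dense open set $U$, the object $E_y$ is then a stable sheaf with polynomial $h$. Its support is connected, $C$-stable and of dimension $c$, so it is an orbit. By Proposition~\ref{p:orbit} and stability, $E_y$ is an $L$-sheaf. These sheaves are pairwise distinct, and those on one orbit form a family of dimension at most $c$. As $\dim U=\dim X$, their supports cover a dense open subset of $X$.

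It suffices to prove that $L$ is admissible. For then $U$ is an open subset of $M_L$ by (F3), compatibly with the Brauer classes. The closure of the graph of $U\subset M_L$ is a component of the support of the kernel of the induced equivalence $\Db(M_L,\mu^{-1})\to\Db(Y,\beta)$. This kernel is invariant under $\omega_{M_L}\boxtimes\omega_Y^{-1}$, because the equivalence commutes with Serre functors. Lemma~\ref{l:det} then gives the $K$-equivalence.

\emph{The case $\beta=0$.} The image of $\Quot_h$ in $X$ is closed and dense, so it is all of $X$. By Remark~\ref{r:quot}, if $F$ is any $L$-sheaf, then $h$ is $m$ times the Hilbert polynomial of $F$ for some integer $m\ge1$. By Proposition~\ref{p:rank}, $\chi(K,E_y)=m\chi(K,F)$ for all $K$ and all $y\in U$. Taking $K=\Phi(\OO_Y)$ gives $m=1$.

\emph{The case of characteristic $0$.} We show that $C$ acts freely on $T$. Granting this, $\MM$ is an algebraic space, and each $p_*F_t$ is the image of a skyscraper sheaf under $\Phi_\MM$. So the $p_*F_t$ are simple. They form a connected flat family of $L$-sheaves meeting every orbit, and $L$ is admissible.

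The stabilizers of $C$ on $X$ lie in the finite kernel of $C\to\Alb_X$, and the action is faithful. So the general orbit is free. Over the free orbits, $\MM$ is the space of $L$-sheaves on $X$. After shrinking $U$, we may therefore regard it as an open subset of both $Y$ and $\MM$, with $\KK|_{U\times Y}$ a line bundle on the graph.

Sending $t$ to the point $s(\Supp F_t)$ defines a morphism $s_T:T\to X$, since this map has closed graph and $T$ is normal. As $T$ is reduced, the flat family $\EE_T$ is scheme-theoretically supported on the fiber product of $s_T$ and $s$.

Suppose that a cyclic group $H\subset C$ of order $d>1$ fixes $t\in T$. Then $H$ lies in the stabilizer $C_x$ of $x=s_T(t)$. Choose a character of $C_x$ which is nontrivial on $H$. It defines a torsion line bundle on the orbit $C/C_x$, which we lift to a torsion element $\xi\in P_X$, of order $e$ say. The pullback of $\xi$ to $C$ is trivial. So the extension of $\Alb_X$ by $\Gm$ defined by $\xi$ splits over $C$, and $\xi$ is $C$-linearized. By construction $H$ acts nontrivially on the fiber $\xi_x$.

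The linearization gives $p^*\xi\simeq s^*\xi$, and hence a $C$-equivariant isomorphism $\EE_T\otimes p^*\xi\simeq\EE_T\otimes s_T^*\xi$. So $\Phi_\MM$ intertwines $\xi$ with the line bundle $\xi_\MM$ obtained by descending $s_T^*\xi$. It follows that $\rho_\Phi^{-1}(\xi)$ fixes $k(y)$ for all $y\in U$. It is therefore a line bundle $\eta$ on $Y$, again of order $e$, and we have an isomorphism
\[
\theta:\KK\otimes\xi_\MM\simeq\KK\otimes\eta .
\]
Trivialize $\xi_\MM^e$ and $\eta^e$. By \eqref{eq:simple}, the $e$-th iterate of $\theta$ is a scalar. Thus $\theta$ restricts to an isomorphism $\theta_U:\xi_\MM|_U\simeq\eta|_U$ whose $e$-th power is a nonzero constant.

We finish with a form of the fixed point argument of Koll\'ar and Szab\'o \cite[Appendix]{RY00}. Identify $H$ with the $d$-th roots of unity, acting on $D=\Spec k[[u]]$ by scaling. Choose formal coordinates $z_i$ at $t$ which are eigenvectors for $H$, of weights $w_i\in\{1,\dots,d\}$. For general $\lambda_i\in k$, the equations $z_i=\lambda_iu^{w_i}$ define an $H$-equivariant arc $\gamma:D\to T$ whose generic point lies over $U$. The induced map from the generic point to $U\subset Y$ is $H$-invariant, and extends to an $H$-invariant morphism $\gamma':D\to Y$. Now $\theta_U$ gives an $H$-equivariant isomorphism $\gamma^*s_T^*\xi\simeq\gamma'^*\eta$ over the generic point. Its $e$-th power is a unit on $D$, so it extends to an isomorphism over $D$. But $H$ acts nontrivially on the closed fiber of the first bundle and trivially on that of the second. This is a contradiction.
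\end{proof}

The stack in Theorem~\ref{t:general} cannot in general be replaced by a moduli space.

\begin{ex}\label{e:stack}
Let $k=\mathbb C$, and let $Z\to\mathbb P^1$ be a general elliptic K3 surface with a section of order two. It has eight fibers of type $I_1$ and eight of type $I_2$. Translation by the section is a symplectic involution $\sigma$ with eight fixed points, which exchanges the components of each $I_2$ fiber \cite[Section 4]{vGS07}. Let $C$ be an elliptic curve with a point $\epsilon$ of order two, and put
\[
X=(C\times Z)/\langle(t_\epsilon,\sigma)\rangle .
\]
This is a smooth threefold with trivial canonical bundle, $q(X)=1$ and $\Aut^0_X=C$. The map $X\to\mathbb P^1$ is an abelian surface fibration with a section $\Sigma$, and all of its fibers are integral.

Let $Y$ be the irreducible component of the relative moduli space of stable sheaves which contains the structure sheaves of the smooth fibers. It is a projective threefold, equidimensional over $\mathbb P^1$, which parameterizes torsion-free sheaves $F$ of rank one on the fibers. It is fine because $\chi(\OO_\Sigma,F)=\pm1$. By \cite[Theorem 1.2]{BM02}, such a component is smooth and its universal sheaf gives an equivalence $\Phi:\Db(Y)\to\Db(X)$.

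The one-dimensional subvariety $L_\Phi\subset C\times P_X$ fixes the structure sheaf of a smooth fiber, so $L_\Phi=C\times0$. The $L_\Phi$-sheaves are the line bundles of degree zero on the orbits. The orbits over the fixed points of $\sigma$ have half the degree of the others. So $L_\Phi$ is not admissible; in fact $\MM=\hat C\times[Z/\sigma]$. Suppose that $\Phi$ were the composite of an $\Alb_Y$-linear equivalence and the transform $\Phi'$ of a moduli space of simple semi-homogeneous sheaves. Then $L_\Phi\subset L_{\Phi'}$, with equality by \eqref{eq:dim}. This is impossible, since $L_{\Phi'}$ is admissible by Theorem~\ref{t:converse}.
\end{ex}

\section{Lagrangians and Finiteness}\label{s:4}

In this section $k=\kb$. Together with Theorems~\ref{t:converse} and~\ref{t:general}, the following result gives Theorem~\ref{E}.

\begin{thm}\label{t:finite}
Let $(X,\alpha)$ be a twisted variety. There is a finite set $\mathcal L$ of abelian subvarieties of $\Aut(X,\alpha)$ with the following property. For every equivalence $\Phi:\Db(Y,\beta)\to\Db(X,\alpha)$, there is an autoequivalence $\Theta_X$ of $\Db(X,\alpha)$ such that $L_{\Theta_X\circ\Phi}\in\mathcal L$.
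\end{thm}

We need two lemmas. Let $W$ be the largest abelian subvariety of $\Aut^0(X,\alpha)$, and let $B$ be its image in $\Aut_X$.

\begin{lem}\label{l:lift}
There is an isotropic $A\subset W$ such that $A\to B$ is an isogeny.
\end{lem}

\begin{proof}
Every Brauer class on an abelian variety is killed by an isogeny. For the part of order prime to the characteristic one uses a multiplication map, and for the rest a power of Frobenius. So there is an isogeny $B'\to B$ whose composite $u:B'\to X$ with an orbit map satisfies $u^*\alpha=0$. Trivialize the gerbe $u^*\XX$. Acting on it defines a homomorphism
\[
W'=(W\times_BB')^0_{\red}\longrightarrow\Aut^0(B',0)=B'\times\widehat{B'}.
\]
This is surjective, since $W'$ maps onto $B'$ and $P_X$ maps onto $0\times\widehat{B'}$. Let $W''$ be the reduced identity component of the preimage of $B'\times0$. It fixes $\OO_{B'}$, so its image in $W$ fixes the twisted sheaf $u_*\OO_{B'}$. This image surjects onto $B$, and we choose $A$ inside it by Poincar\'e reducibility.
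\end{proof}

We use the terminology of \cite[Section 3]{La24}. Let $\mathrm U$ be the group of isometric automorphisms of $A\times\hat A$. It is an arithmetic subgroup of a reductive $\mathbb Q$-group $\mathbf U$, and in particular it is finitely generated. The kernel of an autoequivalence $\Theta$ of $\Db(A)$ is a shifted simple sheaf. Up to a sign on one factor $\hat A$, its stabilizer is the graph of $\rho_\Theta\in\mathrm U$ \cite[Proposition 4.1]{La24}. The kernel of $\Theta\mapsto\rho_\Theta$ is generated by the shift and $(A\times\hat A)(k)$ \cite{Or02}.

\begin{lem}\label{l:arithmetic}
Let $G\subset A$ be a finite subgroup scheme. There is a subgroup $\Gamma\subset\mathrm U$ of finite index, each element of which is $\rho_\Theta$ for some $\Theta$ whose kernel is linearizable for the diagonal action of $G$ by translation. The group $\Gamma$ has finitely many orbits on the Lagrangian abelian subvarieties of $A\times\hat A$.
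\end{lem}

\begin{proof}
First, every $\gamma\in\mathrm U$ has the form $\rho_\Theta$. This is due to Orlov \cite{Or02} in characteristic $0$, and in general it follows from \cite{La24}. Indeed, $\gamma(\hat A)$ is a split Lagrangian. By \cite[Proposition 3.2 and the proof of Proposition 4.7]{La24}, it is the stabilizer of the sheaves in a fine moduli space isomorphic to $A$. We may thus assume that $\gamma(\hat A)=\hat A$. Then $\gamma$ is triangular, and is induced by an automorphism of $A$ and a line bundle.

Let $\mathrm U_G\subset\mathrm U$ be the subgroup which restricts to the identity on $G\times0$. It contains a congruence subgroup. If $\rho_\Theta\in\mathrm U_G$, then the diagonal $G$ stabilizes the kernel of $\Theta$, so a central extension of $G$ by $\Gm$ acts on this kernel. Composition of functors adds these extensions (compare \cite{Pl07}). Their commutator pairings therefore define a homomorphism to an abelian group killed by $|G|$. It vanishes on the shift and on the divisible group $(A\times\hat A)(k)$, so it factors through the finitely generated group $\mathrm U_G$. Its kernel $\Gamma\subset\mathrm U_G$ has finite index. A commutative extension of $G$ by $\Gm$ splits \cite[\S23]{Mum70}, which gives the linearizations.

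The last assertion follows as in \cite{Pol14}. In the isogeny category, a Lagrangian $\Lambda$ has a Lagrangian complement, so $A\times\hat A$ is isometric to $\hat\Lambda\times\Lambda$. In particular $\Lambda$ is isogenous to $\hat A$. Hence $\mathbf U(\mathbb Q)$ acts transitively on the Lagrangians. The stabilizer $\mathbf P$ of $\hat A$ is parabolic, so $\Gamma\backslash\mathbf U(\mathbb Q)/\mathbf P(\mathbb Q)$ is finite \cite[\S15]{Bor69}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:finite}]
Choose $A$ as in Lemma~\ref{l:lift}. It acts on $\XX$ by Lemma~\ref{l:action}, so $\XX$ is pulled back from a gerbe on $S=[X/A]$. The homomorphism $A\to\Alb_X$ has finite kernel. Passing to a suitable quotient of $\Alb_X$ gives an equivariant morphism $f:X\to A/G$ with $G$ finite. Thus $X\to S$ is a base change of the $A$-torsor $A/G\to BG$.

Let $\Theta$ be as in Lemma~\ref{l:arithmetic}. Its linearized kernel is a relative kernel for $A/G$ over $BG$. By Lemma~\ref{l:descent}, the base change of this kernel to $S$ defines an autoequivalence $\Theta_X$ of $\Db(X,\alpha)$. For $x\in f^{-1}(0)$, with orbit map $o_x:A\to\XX$, derived pullback satisfies
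\begin{equation}\label{eq:theta}
o_x^*\circ\Theta_X\simeq\Theta\circ o_x^* .
\end{equation}

Let $j:A\times P_X\to W$ be the addition map, which is an isogeny. Let $r:A\times P_X\to A\times\hat A$ be the surjection given by pulling back line bundles to $A$. Its kernel has dimension $q(X)-\dim A$, and $o_x^*$ intertwines $j(w)$ with $r(w)$ for all $w$.

Given $\Phi$, put $\tilde L=j^{-1}(L_\Phi)^0_{\red}$ and $\Lambda_\Phi=r(\tilde L)$. By \eqref{eq:dim}, $\dim\Lambda_\Phi\ge\dim A$. Choose $y\in Y$ and a point $x\in f^{-1}(0)$ whose $A$-orbit meets $\Supp E_y$. Then $\Lambda_\Phi$ fixes the nonzero object $o_x^*E_y$ of $\Db(A)$. By Lemma~\ref{l:dimension}, $\dim\Lambda_\Phi=\dim A$, and $\Lambda_\Phi$ is the largest abelian subvariety fixing this object. It also fixes a simple semi-homogeneous sheaf on $A$, so it is Lagrangian by \cite[Proposition 3.2]{La24}. Comparing dimensions gives $\tilde L=r^{-1}(\Lambda_\Phi)^0_{\red}$. Hence $\Lambda_\Phi$ determines $L_\Phi$.

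By \eqref{eq:theta}, we have $\Lambda_{\Theta_X\circ\Phi}=\rho_\Theta(\Lambda_\Phi)$. The theorem now follows from Lemma~\ref{l:arithmetic}.
\end{proof}

\end{document}
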